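\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newenvironment{mainthm}[1]{\par\medskip\noindent{\bf Theorem #1.--}\it}{\par\medskip}

\def\C{\mathbf{C}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\bfk{\mathbf{k}}
\def\sO{\mathcal{O}}
\def\G{\mathbb{G}}
\def\bbA{\mathbb{A}}
\def\Aut{{\sf{Aut}}}
\def\Bir{{\sf{Bir}}}
\def\id{{\sf{id}}}
\def\Frac{{\rm Frac}}
\numberwithin{equation}{section}

\begin{document}

\title[A birational characterization of affine varieties]
{Unipotent automorphisms, and a birational characterization of affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a non-commutative unipotent group acts faithfully on an affine variety $X$, then the abstract group $\Aut(X)$ determines the ground field and the birational class of $X$. This holds over all fields of characteristic $0$, and over uncountable algebraically closed fields of any characteristic. In characteristic $0$, an isomorphism between automorphism groups is induced by a birational map on every unipotent subgroup with orbits of dimension at least $3$.
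\end{abstract}

\maketitle

\section{Introduction}

\subsection{Characterization of affine varieties}
Throughout, $\bfk$ and $\bfk'$ are fields of the same characteristic $p\geq 0$. {\sl If $p=0$ they are arbitrary; if $p>0$ they are algebraically closed and uncountable.} Varieties are geometrically integral, and unipotent groups are smooth and connected algebraic groups.

Let $X$ and $X'$ be affine varieties over $\bfk$ and $\bfk'$. A {\bf twisted birational map} from $X$ to $X'$ is a field isomorphism $\psi\colon\bfk(X)\to\bfk'(X')$ such that $\psi(\bfk)=\bfk'$. It is a {\bf twisted isomorphism} if moreover $\psi(\sO(X))=\sO(X')$. Once $\bfk$ is identified with $\bfk'$ by $\psi$, these are ordinary birational maps and isomorphisms.

\begin{mainthm}{A}
Let $X$ be an affine variety over $\bfk$ on which some non-commutative unipotent group acts faithfully. Let $X'$ be an affine variety over $\bfk'$. If the abstract groups $\Aut(X)$ and $\Aut(X')$ are isomorphic, there is a twisted birational map from $X$ to $X'$. In particular, $\bfk\simeq\bfk'$ and $\dim(X)=\dim(X')$.
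\end{mainthm}

The hypothesis means that some principal open subset of $X$ is a product $B\times\bbA^2$ (see Remark~\ref{rem:hyp}). It requires neither normality, nor rationality, nor a torus action, nor a dense orbit. It holds for split semisimple groups, for the Russell cubic, for the hypersurfaces $uv=f(z_1,\dots,z_m)$ with $m\geq 2$ and $f\neq0$, and for $Y\times\bbA^1$ whenever $\G_a$ acts non-trivially on $Y$. Both the hypothesis and the conclusion are sharp:

\smallskip

$\bullet$ Commutative unipotent groups do not suffice. One and the same abstract group is the automorphism group of a smooth complex variety $B\times\bbA^1$ in every dimension $\geq 2$ (Example~\ref{eg:one}).

\smallskip

$\bullet$ The birational map cannot be replaced by an isomorphism. Uncountably many non-isomorphic smooth complex threefolds satisfy the hypothesis and share the same automorphism group (Example~\ref{eg:two}).

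\subsection{Previous results}
The model for such statements is the theorem of Filipkiewicz, according to which a manifold is determined by its group of diffeomorphisms~\cite{Fil}. In affine geometry, the known analogues concern varieties on which an algebraic group acts with a dense orbit. Over an uncountable algebraically closed field, Cantat, Regeta and Xie treated the affine space, even among connected reducible varieties, and expressed the wish for weaker assumptions on the field~\cite{CRX}. Toric surfaces were studied in~\cite{LRU}. Regeta and van Santen extended these results to toric and smooth spherical varieties other than tori, over uncountable algebraically closed fields of characteristic $0$; for such fields they also proved that isomorphisms between automorphism groups preserve unipotent elements~\cite{RvS}. On the other hand, two generic Danielewski surfaces have isomorphic automorphism groups~\cite{LR}.

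For the larger group $\Bir(X)$, rational varieties are characterized in~\cite{RUvS} and complex ruled varieties in~\cite{CERUS}. There, the multiplicative group of a function field is available as a group of birational transformations. In Theorem~A there may be no dilatation at all, and the multiplication has to be extracted from commutators.

\subsection{Geometric isomorphisms}
With one more dimension, the isomorphism of groups is itself geometric.

\begin{mainthm}{B}
Assume $p=0$. Let $\varphi\colon\Aut(X)\to\Aut(X')$ be an isomorphism of abstract groups, and let $V\subset\Aut(X)$ be a unipotent group whose general orbit has dimension $\geq 3$. Then the restriction of $\varphi$ to $V(\bfk)$ is the conjugation by a twisted birational map from $X$ to $X'$.
\end{mainthm}

The same map works for all automorphisms that act tamely on the generic fiber of the quotient by $V$ (Theorem~\ref{thm:tame}). For $X=X'=\bbA^n_\C$, this is due to Kraft and Stampfli~\cite{KS}, following D\'eserti's work on the plane~\cite{Des}.

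We also obtain two biregular statements. If $W$ is a closed subset of $X$, we write $\Aut(X,W)$ for its stabilizer in $\Aut(X)$.

\begin{mainthm}{C}
Let $X'$ be a normal affine variety over $\bfk'$.
\begin{enumerate}
\item Let $B$ be any normal affine variety over $\bfk$. If $\Aut(X')$ is isomorphic to $\Aut(B\times\bbA^2)$, there is a twisted isomorphism from $B\times\bbA^2$ to $X'$.
\item Assume $p=0$. Let $W\subset\bbA^n_\bfk$ be any non-empty closed subset of codimension $\geq 4$, and let $W'\subsetneq X'$ be closed. If $\Aut(X',W')$ is isomorphic to $\Aut(\bbA^n_\bfk,W)$, there is a twisted isomorphism from $\bbA^n_\bfk$ to $X'$ that maps $W$ onto $W'$.
\end{enumerate}
\end{mainthm}

The proofs have two steps. In Section~\ref{sec:images}, we show that an isomorphism maps the translations along an $\bbA^1$-fibration to the translations along another one. Over uncountable algebraically closed fields of characteristic $0$, this is close to~\cite{RvS}. For $p>0$ we rely on~\cite[Theorem B]{CRX}. For $p=0$, cardinality arguments are replaced by an estimate on degrees, proved in the appendix. In Section~\ref{sec:A}, we recover a function field from the commutators of translations; the idea goes back to Mal'cev's reconstruction of a ring from its Heisenberg group~\cite{Mal}. The method does not cover countable fields of positive characteristic.

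\section{Cylinders and translations}

\subsection{Notation}
We fix a closed subset $W\subsetneq X$, possibly empty, and set
\[
A=\sO(X),\qquad G=\Aut(X,W).
\]
The ideal of $W$ is denoted by $I$. We let $G$ act on $A$ and $\bfk(X)$ by $g(f)=f\circ g^{-1}$, and regard it as a group of field automorphisms. The same notation, with primes, is used for a second pair $(X',W')$. Theorems~A and~B will be proved for an arbitrary isomorphism
\[
\varphi\colon G\to G'.
\]
We shall often use the following fact: if $c\neq0$ and $f$ are elements of $\bfk(X)$ such that $cf^m\in A$ for all $m\geq 0$, then $f$ is integral over the noetherian ring~$A$.

\subsection{Cylinders}
A {\bf cylinder} is a subfield $F=\bfk(X)^V$, where $V$ is a unipotent group that acts on $X$ and preserves $W$. Its {\bf rank} $r$ is the transcendence degree of $\bfk(X)$ over $F$, that is, the dimension of the general orbit. Since $\bfk$ is perfect and infinite, $V(\bfk)$ is dense in $V$, and $V$ has a central series $1=V_0\subset\dots\subset V_m=V$ with quotients $\G_a$. The next lemma is a classical form of Rosenlicht's cross-section theorem.

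\begin{lem}\label{lem:frame}
Set $R=A\cap F$. Then $F=\Frac(R)$, and $AF$ is a polynomial ring $F[x_1,\dots,x_r]$ in variables that satisfy
\[
v(x_i)-x_i\in F[x_1,\dots,x_{i-1}]\qquad(\forall v\in V(\bfk)).
\]
If $V_1$ acts non-trivially, we may assume that $\bfk(X)^{V_1}=F(x_1,\dots,x_{r-1})$.
\end{lem}

\begin{proof}
A non-zero rational representation of $V$ has a non-zero fixed vector. Applied to the ideal of denominators of an element of $F$, this gives $F=\Frac(R)$. The same holds for $V_1$.

Set $C_i=(AF)^{V_i}$, so that $C_m=F$. The group $V_i/V_{i-1}=\G_a$ acts on $C_{i-1}$ and commutes with $V$. Suppose that this action is non-trivial. For $z\in C_{i-1}$, the image of $z$ by $t\in\G_a$ is a polynomial in $t$; let $d$ be the least positive degree of these polynomials. By the local slice theorem (see~\cite{CML}), if $z$ has degree $d$ and leading coefficient $c$, then $c\in C_i$ and $C_{i-1}[1/c]$ is the polynomial ring $C_i[1/c][z]$. Together with $0$, these leading coefficients form a $V$-stable ideal of $C_i$. It contains a non-zero element of $F$, hence it contains $1$. Taking $c=1$, we get $C_{i-1}=C_i[z]$. For $v\in V(\bfk)$, the element $v(z)-z$ has degree $<d$, so it lies in $C_i$.
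\end{proof}

A {\bf frame} of $F$ is any $r$-tuple such that $AF=F[x_1,\dots,x_r]$. After multiplication by an element of $R$, a frame is contained in $A$. For $P\in F[x_j;\,j\neq i]$, we denote by $e_i(P)$ the $F$-automorphism of $\bfk(X)$ that maps $x_i$ to $x_i+P$ and fixes the other variables.

\begin{lem}\label{lem:h}
Given a frame, there exists $h\in R\setminus\{0\}$ with the following property: for every $i$ and every $f\in A\cap F[x_j;\,j\neq i]$, the automorphism $e_i(hf)$ belongs to $G$ and induces the identity on $A/fI$.
\end{lem}

\begin{proof}
The ideal $I$ is non-zero and $V$-stable, so it meets $R\setminus\{0\}$. Thus every element of $AF$ is mapped into $I$ by multiplication with some element of $R\setminus\{0\}$. For $a$ in a finite generating set of $A$, write $e_i(t)(a)=a+\sum_{l\geq1}t^la_{i,l}$ with $a_{i,l}\in AF$. Choose $h$ such that all $ha_{i,l}$ are in $I$. Then $e_i(\pm hf)(a)-a\in fI$.
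\end{proof}

Consequently, the field generated by $F$ and some of the $x_i$ is again a cylinder, and the remaining variables form a frame of it. Cylinders of rank $1$ and $2$ will be called {\bf rulings} and {\bf planes}.

\begin{rem}\label{rem:hyp}
If $r\leq 1$, then $V$ acts by translations. So a faithful action of a non-commutative unipotent group has rank $\geq2$, and provides a plane. Conversely, if $(x,y)$ is a frame of a plane, contained in $A$, the maps
\[
(x,y)\mapsto(x+ha,\;y+hbx+h^2c)\qquad(a,b,c\in\bfk)
\]
form a Heisenberg group in $G$. Moreover, $A[1/s]=R[1/s][x,y]$ for some $s\in R\setminus\{0\}$. Finally, if a principal open set $\{s\neq0\}$ is a product $B\times\bbA^2$, the translations of $\bbA^2$, multiplied by a high power of $s$, extend to $X$ and give a plane for $W=\emptyset$.
\end{rem}

\subsection{Translations along a ruling}
Let $L$ be a ruling, with frame $y$, and set $R=A\cap L$. For $c\in L$, let $t_c$ be the $L$-automorphism $y\mapsto y+c$. The commutative group
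\[
U_L=G\cap\{t_c\;;\;c\in L\}
\]
does not depend on $y$. Once $y$ is chosen, we identify $U_L$ with an additive subgroup of $L$. It contains $hR$ for some $h\neq 0$, by Lemma~\ref{lem:h}.

If $g\in G$ preserves $L$, it preserves $AL=L[y]$. Hence $g(y)=ay+b$ with $a\in L^*$ and $b\in L$, and
\begin{equation}\label{eq:conj}
g\,t_c\,g^{-1}=t_{g(c)/a}.
\end{equation}

\begin{lem}\label{lem:cent}
Let $S$ be an infinite subgroup of $U_L$.
\begin{enumerate}
\item The fixed field of $S$ is $L$. The centralizer of $S$ in $G$ preserves $L$ and normalizes $U_L$.
\item If $S$ has finite index in $U_L$, its centralizer in $G$ is $U_L$.
\end{enumerate}
\end{lem}

\begin{proof}
A rational function of $y$ with infinitely many periods is constant; this gives (1). For (2), let $g$ centralize $S$. By~\eqref{eq:conj}, $g(c)=ac$ for all $c\in S$. Given $f\in R$, the set of $\lambda\in\bfk$ for which $\lambda h$ and $\lambda hf$ are in $S$ has finite index in $\bfk$. So $f$ is a quotient of two elements of $S$, and $g(f)=f$. Thus $g$ is the identity on $L$, and $a=1$.
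\end{proof}

\section{Images of translation groups}\label{sec:images}

\begin{pro}\label{pro:rulings}
Let $K$ be a plane, with frame $(x,y)$, and let $L=K(x)$. There is a unique ruling $L'$ of $(X',W')$ such that $\varphi(U_L)=U_{L'}$.
\end{pro}

Uniqueness follows from Lemma~\ref{lem:cent}(1). The rest of this section proves existence.

\subsection{An infinite intersection suffices}

\begin{lem}\label{lem:overlap}
Let $L$ and $L'$ be rulings of $(X,W)$ and $(X',W')$. If $\varphi(U_L)\cap U_{L'}$ is infinite, then $\varphi(U_L)=U_{L'}$.
\end{lem}

\begin{proof}
Set $M=\varphi(U_L)$ and $S=M\cap U_{L'}$. Both $M$ and $U_{L'}$ centralize $S$. By Lemma~\ref{lem:cent}(1), applied in $G$ and in $G'$, they normalize each other, so $[M,U_{L'}]\subset S$.

Choose the frame $y'$ of $L'$ in such a way that $t_1\in S$. By~\eqref{eq:conj}, every $v\in M$ satisfies $v(y')-y'\in L'$ and acts on $U_{L'}\subset L'$ by $c\mapsto v(c)$. For $v,w\in M$ and $c\in U_{L'}$, the element $w(c)-c$ lies in $S$, hence is fixed by $v$. Taking $c=h'f$, we obtain
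\[
vw(h')\,vw(f)-v(h')\,v(f)-w(h')\,w(f)+h'f=0\qquad(\forall f\in A'\cap L').
\]
By Dedekind's independence of characters, one of $v$, $w$, $vw$ is the identity on $A'\cap L'$, hence on $L'$. Therefore the image of $M$ in the automorphism group of $L'$ has order at most $2$. Its kernel $M_0$ is contained in $U_{L'}$. Since $U_{L'}$ centralizes $M_0$, Lemma~\ref{lem:cent}(2), applied in $G$, gives $U_{L'}\subset M$. Then $M$ centralizes $U_{L'}$, and the same lemma in $G'$ gives $M\subset U_{L'}$.
\end{proof}

A subgroup $\G_a$ of $G'$ is contained in $U_{L'}$, where $L'$ is its field of invariants (Lemma~\ref{lem:frame}). It remains to find a subgroup $\G_a$ of $G'$ with infinitely many elements in $\varphi(U_L)$.

\subsection{Positive characteristic}
We use~\cite[Theorem B]{CRX}: {\sl over an algebraically closed field, an irreducible algebraic subvariety of the ind-group $\Aut(X')$ which contains the identity, and whose elements commute pairwise, generates an algebraic subgroup.}

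\begin{lem}\label{lem:charp}
Assume $p>0$. Let $M$ be an uncountable commutative subgroup of $G'$, of exponent $p$, which is the centralizer of a subset of $G'$. Then $M$ contains a subgroup $\G_a$.
\end{lem}

\begin{proof}
The groups $G'$ and $M$ are closed in $\Aut(X')$, so $M$ is a countable union of algebraic subsets. Being uncountable, it contains an irreducible curve, and after a translation this curve passes through the identity. It generates a connected affine algebraic group of positive dimension. This group has exponent $p$, so it is unipotent and contains $\G_a$.
\end{proof}

By Lemma~\ref{lem:cent}(2), this applies to $\varphi(U_L)$, and Proposition~\ref{pro:rulings} is proved for $p>0$.

\subsection{Characteristic zero}
Set $n=\dim(X')$, and let $\kappa=\kappa(n)$ be the constant of Proposition~\ref{pro:growth}. We shall use a standard fact on distortion (see~\cite{Osin}): {\sl if $u$ belongs to the $c$-th term of the lower central series of a finitely generated nilpotent group, the word length of $u^q$ is $O(|q|^{1/c})$.} Here the first term is the group itself.

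\subsubsection{Two nilpotent groups}
Assume that $x,y\in A$, and take $h$ as in Lemma~\ref{lem:h}. Fix an integer $m\geq(\kappa+1)n$ and set $m'=3m+1$. The following $K$-automorphisms belong to $G$:
\[
\tau\colon(x,y)\mapsto(x+h^2,y),\qquad
u_j\colon(x,y)\mapsto\Bigl(x,\;y+h^{2m'+1}\binom{x/h^2}{j}\Bigr)
\]
for $0\leq j\leq m'$. The $u_j$ commute, $\tau$ commutes with $u_0$, and $\tau u_j\tau^{-1}=u_ju_{j-1}$ for $j\geq1$. So the groups
\[
\Gamma=\langle\tau,u_0,\dots,u_m\rangle\quad\text{and}\quad\Gamma^+=\langle\tau,u_0,\dots,u_{m'}\rangle
\]
are nilpotent. An element of length $\leq t$ in $\Gamma$ can be written $u_0^{q_0}\cdots u_m^{q_m}\tau^q$, with $|q|\leq t$ and $q_j=O(t^{m+1})$. For $j\leq m$, the element $u_j$ lies in the term of index $2m+2$ of the lower central series of $\Gamma^+$; hence $u_j^{q_j}$ has length $O(\sqrt t)$ in $\Gamma^+$. Likewise, $\tau^q$ has length $O(\sqrt t)$ in the Heisenberg group generated by $(x+hy,y)$ and $(x,y+h)$.

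Thus the ball of radius $t$ in $\Gamma$ is contained in a ball of radius $O(\sqrt t)$ in a fixed finitely generated subgroup of $G$. Degrees are at most exponential in the word length, so Proposition~\ref{pro:growth} applies to $\varphi(\Gamma)$. For $j\leq n$, the length of $u_j^q$ in $\Gamma$ is $O(|q|^{1/(m-n+1)})$, and we obtain
\[
\deg(\varphi(u_j)^q)=O\bigl(|q|^{\kappa/(m-n+1)}\bigr)=o(|q|^{1/n}).
\]
By Lemma~\ref{lem:finite}, the automorphisms $v_j=\varphi(u_j)$, $0\leq j\leq n$, act locally finitely on $A'$.

\subsubsection{A unipotent element}
Extend the scalars to an algebraic closure of $\bfk'$. Since $v_0,\dots,v_n$ commute, they preserve a finite dimensional subspace that generates $A'$. The Zariski closure of $\langle v_0,\dots,v_n\rangle$ is therefore a commutative linear algebraic subgroup $C$ of $\Aut(X')$. Its neutral component is the product of a unipotent group $C_u$ and a torus $C_s$, and $\dim(C_s)\leq n$ because $C_s$ acts faithfully on $X'$.

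The element $\varphi(\tau)$ normalizes $C$. The endomorphism $\eta(c)=\varphi(\tau)c\varphi(\tau)^{-1}c^{-1}$ of $C$ maps $v_j$ to $v_{j-1}$ and $v_0$ to $\id$. It is nilpotent, and the character lattice of $C_s$ has rank $\leq n$, so $\eta^n$ is trivial on $C_s$. Choose $e\geq1$ with $v_n^e\in C_sC_u$. Then $v_0^e=\eta^n(v_n^e)$ lies in $C_u$.

So $v_0^e=\exp(D)$, where $D=\log(v_0^e)$ is a locally nilpotent derivation of $A'$, defined over $\bfk'$, that preserves $I'$. Since $u_0$ has infinite order, the subgroup $\{\exp(tD)\}$ of $G'$ has infinitely many elements in $\varphi(U_L)$. This completes the proof of Proposition~\ref{pro:rulings}.

\section{Proof of Theorem~A}\label{sec:A}

By Remark~\ref{rem:hyp}, there is a plane $K$. We fix a frame $(x,y)$ contained in $A$, and set $R=A\cap K$. Let $h$ be given by Lemma~\ref{lem:h}.

\subsection{The triangular group}\label{par:triangular}
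Set $L_1=K(x)$, $L_2=K(y)$, and $U=U_{L_1}$. Using the frame $y$ of $L_1$, we have
\[
hR[x]\subset U\subset A\cap K[x].
\]
Set $Z=U\cap K$. Let $T$ be the group of elements of $G$ which fix $K$ pointwise and have the form
\[
(x,y)\mapsto(x+a,\;y+P(x)),\qquad a\in K,\;P\in K[x].
\]
The map $g\mapsto a$ identifies $T/U$ with a group $N$ such that $hR\subset N\subset R$. The element $a\in N$ acts on $U$ by $P\mapsto P(x+a)$.

\begin{lem}\label{lem:T}
An element $g\in G$ that centralizes $Z$ fixes $K$ pointwise and has the form $(x,y)\mapsto(ex+a,y+P(x))$, with $e\in K^*$ and $a\in K$. The group $T$ is the set of elements that centralize $Z$ and act locally unipotently on $U$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:cent}(1), $g$ preserves $L_1$. By~\eqref{eq:conj}, the ratio $g(c)/c$, for $c\in Z\setminus\{0\}$, is the coefficient of $y$ in $g(y)$. Since $hR\subset Z$, it follows that $g$ fixes $R$ pointwise and that this coefficient is $1$. Moreover, $g$ preserves $AK=K[x,y]$ and $AK\cap L_1=K[x]$, so it has the stated form. It acts on $U$ by $Q\mapsto Q(ex+a)$. Testing on $Q=hx$, we see that this action is locally unipotent exactly when $e=1$.
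\end{proof}

Let $L_1'$ and $L_2'$ be the rulings associated to $L_1$ and $L_2$ by Proposition~\ref{pro:rulings}.

\begin{lem}\label{lem:plane}
The field $K'=L_1'\cap L_2'$ is a plane, with a frame $(x',y')$ contained in $A'$ such that $L_1'=K'(x')$. The groups $U'$, $Z'$, $T'$ attached to this frame are the images of $U$, $Z$, $T$ by $\varphi$.
\end{lem}

\begin{proof}
Let $N_0\subset U_{L_2}$ be the group of elements of $G$ of the form $(x+a,y)$ with $a\in K$. Then $Z$ is the centralizer of $U\cup N_0$, and $N_0$ is the centralizer of $U_{L_2}\cup Z$. Hence $\varphi(Z)$ and $\varphi(N_0)$ contain subgroups $\lambda$ and $\mu$ isomorphic to $\G_a$. For $p>0$ this is Lemma~\ref{lem:charp}. For $p=0$, their elements are exponentials of locally nilpotent derivations, and a centralizer that contains $\exp(D)$ contains all $\exp(tD)$.

The groups $\lambda$ and $\mu$ commute, and their fields of invariants are $L_1'$ and $L_2'$. These fields are distinct, algebraically closed in $\bfk'(X')$, and of the same transcendence degree; so $\mu$ acts non-trivially on $L_1'$. Lemma~\ref{lem:frame}, applied to $V=\lambda\times\mu$ and $V_1=\lambda$, provides the frame.

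The elements of $\varphi(Z)\subset K'[x']$ commute with $\mu$, so they are invariant under infinitely many translations of $x'$. Thus $\varphi(Z)\subset Z'$. Conversely, an element $g$ of $\varphi(N_0)$ fixes $K'\subset L_2'$ pointwise and centralizes $\varphi(Z)$. By~\eqref{eq:conj}, the coefficient of $y'$ in $g(y')$ is $1$, so $g$ centralizes $Z'$. This gives $Z'\subset\varphi(Z)$. Finally, $\varphi(T)=T'$ by Lemma~\ref{lem:T}.
\end{proof}

So $\varphi$ induces additive bijections $\alpha\colon N\to N'$ and $\beta\colon U\to U'$ such that $\beta(Z)=Z'$ and
\begin{equation}\label{eq:equiv}
\beta\bigl(P(x+a)\bigr)=(\beta P)\bigl(x'+\alpha(a)\bigr)\qquad(\forall P\in U,\;\forall a\in N).
\end{equation}

\subsection{Polynomials of degree one}\label{par:linear}
Let $\Lambda$ be the group of all $P\in U$ such that
\[
\langle P,a\rangle:=P(x+a)-P(x)
\]
lies in $Z$ for every $a\in N$. Since $N$ is infinite, this means that $P-P(0)$ is an additive polynomial. By~\eqref{eq:equiv}, $\beta(\Lambda)=\Lambda'$. If $p=0$, it follows that $\beta$ and $\beta^{-1}$ preserve the polynomials of degree $1$. If $p>0$, we must distinguish $x$ from $x^p$.

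\begin{lem}\label{lem:additive}
Assume that $p=0$ or $K\neq\bfk$. Let $Q\in K[x]$ be an additive polynomial such that $Q(K)$ contains a non-zero ideal of $R$. Then $\deg(Q)=1$.
\end{lem}

\begin{proof}
Otherwise $p>0$, and the leading term of $Q$ is $cx^{p^e}$ with $e\geq1$. Choose $f\in R\setminus\bfk$, and a surjective valuation $\nu\colon K^*\to\Z$ with $\nu(f)<0$. All sufficiently negative values of $\nu$ on $Q(K)$ are congruent to $\nu(c)$ modulo $p$. As $K=\Frac(R)$, there is $r\in R\setminus\{0\}$ with $\nu(r)$ prime to $p$. If $s\neq0$ is in the ideal and $m$ is large, then $\nu(sf^m)$ and $\nu(sf^mr)$ are very negative and are not congruent. This is a contradiction.
\end{proof}

Assume $p>0$, and say that $P\in\Lambda$ is {\bf large} if $\langle\Lambda,a\rangle\subset\langle P,N\rangle$ for some $a\in N\setminus\{0\}$. This property is preserved by $\beta$ and $\beta^{-1}$.

Every $P\in U$ of degree $1$ is large. Indeed, $\langle P,N\rangle$ contains $sR$, where $s=\langle P,h\rangle\in R\setminus\{0\}$. By Lemma~\ref{lem:h}, the automorphism $(x+hs,y)$ is the identity modulo $sA$. Since $\Lambda\subset A$, we get $\langle\Lambda,hs\rangle\subset sA\cap K=sR$.

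Conversely, $\langle\Lambda,a\rangle$ contains the ideal $haR$. So, if $K\neq\bfk$, large polynomials have degree $1$ by Lemma~\ref{lem:additive}; in particular, $hx^p$ is not large. If $K=\bfk$, then $N=Z=\bfk$ and all elements of $\Lambda\setminus Z$ are large.

It follows that $K=\bfk$ if and only if $K'=\bfk'$. In that case $X$ and $X'$ are affine planes. The fields $\bfk$ and $\bfk'$ are algebraically closed, of the same characteristic and of the same uncountable cardinality, so they are isomorphic, and there is a twisted isomorphism from $X$ to $X'$.

{\sl From now on, we exclude the case where $p>0$ and $K=\bfk$.} Then, in every characteristic, $\beta$ and $\beta^{-1}$ preserve the polynomials of degree $1$.

\subsection{The function field}

\begin{pro}\label{pro:sigma}
There is a field isomorphism $\sigma\colon K\to K'$ such that
\begin{equation}\label{eq:sigma}
\sigma(a/b)=\alpha(a)/\alpha(b)\qquad(\forall a\in N,\;\forall b\in N\setminus\{0\}).
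\end{equation}
It maps $\bfk$ onto $\bfk'$. If $X$ and $X'$ are normal, it maps $R$ onto $R'=A'\cap K'$.
\end{pro}

\begin{proof}
Let $E\supset hR$ be the group of all $l\in K$ such that $lx+c\in U$ for some $c\in K$, and define $E'$ similarly. By \S~\ref{par:linear}, $\beta$ induces an additive bijection $\gamma\colon E\to E'$. Equation~\eqref{eq:equiv} gives
\begin{equation}\label{eq:bilinear}
\beta(la)=\gamma(l)\,\alpha(a)\qquad(\forall l\in E,\;\forall a\in N).
\end{equation}
Let $f\in K$, and write $f=l_1/l_2$ with $l_1,l_2\in E$. Whenever $f=a/b$ with $a,b\in N$, we have $l_2a=l_1b$; by~\eqref{eq:bilinear}, $\alpha(a)/\alpha(b)=\gamma(l_1)/\gamma(l_2)$. So~\eqref{eq:sigma} defines a map $\sigma\colon K\to K'$.

Given $f,g\in K^*$, choose $b\in N\setminus\{0\}$ such that $fb$, $gb$ and $fgb$ are in $N$. This is possible because $hR\subset N$. Then
\[
\sigma(f+g)=\frac{\alpha(fb)+\alpha(gb)}{\alpha(b)},\qquad
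\sigma(fg)=\frac{\alpha(fgb)}{\alpha(gb)}\cdot\frac{\alpha(gb)}{\alpha(b)}.
\]
Thus $\sigma$ is a homomorphism of fields. It is onto, since every element of $K'$ is a quotient of two elements of $N'$.

If $f\in R$, then $\alpha(h)\sigma(f)^m=\alpha(hf^m)\in N'\subset A'$ for all $m\geq 0$. So $\sigma(R)$ lies in the normalization $\tilde A'$ of $A'$. The same argument applies to $\sigma^{-1}$, and this proves the last assertion.

It remains to compare the ground fields. The elements of $\bfk$ that are algebraic over the prime field form an infinite field $\bfk_0$, and $\sigma(\bfk_0)\subset\bfk'$ because $\bfk'$ is algebraically closed in $\bfk'(X')$. Let $f\in\bfk$. For every $c\in\bfk_0\setminus\{f\}$, the function $\sigma(f)-\sigma(c)$ is a unit of $\tilde A'$. A non-constant regular function omits only finitely many values, so $\sigma(f)\in\bfk'$. By symmetry, $\sigma(\bfk)=\bfk'$.
\end{proof}

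We have $\bfk(X)=K(x,y)$ and $\bfk'(X')=K'(x',y')$. Extending $\sigma$ by $x\mapsto x'$ and $y\mapsto y'$, we obtain a twisted birational map. Theorem~A is proved.

\section{Proof of Theorem~B}

In this section $p=0$, $F$ is a cylinder of rank $r\geq3$, and $R=A\cap F$. Two frames of $F$ are {\bf tamely equivalent} if they differ by a tame automorphism of $\bbA^r_F$, that is, by a composition of affine and triangular automorphisms. By Lemma~\ref{lem:frame}, Theorem~B is a special case of the following result.

\begin{thm}\label{thm:tame}
Let $(x_1,\dots,x_r)$ be a frame of $F$. There is a twisted birational map $\psi$ such that $\varphi(g)=\psi g\psi^{-1}$ for every $g\in G$ which satisfies $g(F)=F$ and maps this frame to a tamely equivalent one.
\end{thm}

Set $L_i=F(x_j;\,j\neq i)$. We say that a field isomorphism $\psi\colon\bfk(X)\to\bfk'(X')$ {\bf induces $\varphi$ along $L_i$} if, for every $P\in F[x_j;\,j\neq i]$, there is a non-zero ideal $J_P$ of $R$ such that
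\[
e_i(cP)\in G\quad\text{and}\quad\varphi(e_i(cP))=\psi\,e_i(cP)\,\psi^{-1}\qquad(\forall c\in J_P).
\]
This depends only on $F$ and $L_i$. Indeed, they determine the ring $F[x_j;\,j\neq i]=AF\cap L_i$, and they determine $x_i$ up to a factor in $F^*$ and the addition of an element of this ring.

\subsection{Uniqueness}
We start with an observation. Let $c\in L^*$, and suppose that $z\in L(y)$ satisfies $t_c(z)=z+c'$ with $c'\in L$. Then $z-(c'/c)y$ is fixed by $t_c$, which has infinite order; hence
\begin{equation}\label{eq:affine}
z\in(c'/c)\,y+L.
\end{equation}

\begin{lem}\label{lem:unique}
If $i\neq j$, at most one isomorphism induces $\varphi$ along both $L_i$ and $L_j$.
\end{lem}

\begin{proof}
Two such isomorphisms differ by an automorphism $\theta$ of the field $\bfk(X)$. For each $P$, it commutes with $e_i(cP)$ for all $c$ in a non-zero ideal $J_P$. In particular, $\theta$ preserves $L_i$. If $\theta$ commutes with $e_i(Q)$ and $Q\neq 0$, then $e_i(Q)(\theta x_i)=\theta x_i+\theta Q$. By~\eqref{eq:affine}, the ratio $\theta(Q)/Q$ does not depend on $Q$. Comparing $Q=c$ and $Q=cP$ for a non-zero $c\in J_1\cap J_P$, we get $\theta(P)=P$. So $\theta$ is the identity on $L_i$, and similarly on $L_j$. These two fields generate $\bfk(X)$.
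\end{proof}

\subsection{Existence}

\begin{lem}\label{lem:exist}
There is a twisted birational map that induces $\varphi$ along $L_1,\dots,L_r$.
\end{lem}

\begin{proof}
Assume that the $x_i$ are in $A$, and take $h$ as in Lemma~\ref{lem:h}. For $i\neq j$, set
\[
S_i=R[x_l;\,l\neq i],\qquad S_{ij}=R[x_l;\,l\neq i,j],\qquad K_{ij}=\Frac(S_{ij}).
\]
By Proposition~\ref{pro:rulings}, $\varphi(U_{L_i})=U_{L_i'}$. Write $\varphi(e_i(h^2))=\exp(D_i)$. The logarithm of any element of $U_{L_i'}$ is a multiple of $D_i$ by an element of $L_i'$. So there is an injective additive map $\psi_i\colon S_i\to L_i'$, with $\psi_i(1)=1$, such that
\begin{equation}\label{eq:psii}
\varphi(e_i(h^2f))=\exp(\psi_i(f)D_i)\qquad(\forall f\in S_i).
\end{equation}

Apply Section~\ref{sec:A} to the plane $K_{ij}$ and its frame $(x,y)=(x_j,x_i)$. We obtain $K'$, $x'$, $\alpha$, $\beta$, $\sigma$, and we have $\psi_i(f)=\beta(h^2f)/\beta(h^2)$. Extend $\beta$ by $\Q$-linearity. By~\eqref{eq:equiv}, it intertwines two locally unipotent operators, hence their logarithms:
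\[
\beta\Bigl(a\,\frac{\partial P}{\partial x_j}\Bigr)=\alpha(a)\,\frac{\partial(\beta P)}{\partial x'}\qquad(\forall P\in U,\;\forall a\in N).
\]
Let $f\in S_i$ and $u\in S_{ij}$. Choose $P\in hS_i$ with $\partial P/\partial x_j=hf$, and compare the cases $a=hu$ and $a=h$. By~\eqref{eq:sigma}, we get $\beta(h^2uf)=\sigma(u)\beta(h^2f)$. In other words, $\psi_i=\sigma$ on $S_{ij}$ and
\[
\psi_i(uf)=\psi_i(u)\,\psi_i(f)\qquad(\forall u\in S_{ij},\;\forall f\in S_i).
\]
Since $r\geq3$, the rings $S_{ij}$, for $j\neq i$, generate $S_i$. Thus $\psi_i$ is a ring homomorphism, and it extends to $L_i$. We have $\psi_i(K_{ij})=K'$, and $\psi_i(x_j)$ has degree $1$ in $x'$. So $\psi_i\colon L_i\to L_i'$ is an isomorphism, and it maps $\bfk$ onto $\bfk'$.

The automorphism $\exp(D_j)$ fixes $K'$ and translates $x'$ by $\alpha(h^2)$. By~\eqref{eq:psii}, for $u\in S_{ij}$, the automorphism $\varphi(e_j(h^2u))$ translates $x'$ by $\psi_j(u)\alpha(h^2)$. On the other hand, it translates $x'$ by $\alpha(h^2u)=\sigma(u)\alpha(h^2)$. Hence $\psi_j=\sigma=\psi_i$ on $K_{ij}$.

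In particular, all the $\psi_i$ agree on $F$, and $z_j:=\psi_i(x_j)$ does not depend on $i\neq j$. Equation~\eqref{eq:equiv}, for $P=h^2x_j$ and $a=h^2$, gives
\begin{equation}\label{eq:zj}
\exp(D_j)(z_j)=z_j+\psi_j(h^2).
\end{equation}
By~\eqref{eq:affine}, $\bfk'(X')=L_j'(z_j)$. Extend $\psi_1$ to an isomorphism $\psi\colon\bfk(X)\to\bfk'(X')$ by $\psi(x_1)=z_1$. Then $\psi(x_j)=z_j$ for all $j$, so $\psi$ extends every $\psi_i$. By~\eqref{eq:psii} and~\eqref{eq:zj}, for $f\in S_i$, the automorphism $\varphi(e_i(h^2f))$ fixes $\psi(L_i)$ and maps $\psi(x_i)$ to $\psi(x_i+h^2f)$. It is therefore equal to $\psi\,e_i(h^2f)\,\psi^{-1}$.
\end{proof}

\subsection{Change of frame and conclusion}
Lemmas~\ref{lem:unique} and~\ref{lem:exist} attach a unique map $\psi$ to each frame of $F$. Consider the following changes of frame: a permutation of the variables, the multiplication of a variable by an element of $F^*$, and the replacement of $x_1$ by $x_1+cx_2^m$, with $c\in F$ and $m\geq0$. The first two preserve the set of the $L_i$, and the third one preserves $L_1$ and $L_3$. By Lemma~\ref{lem:unique}, none of them modifies $\psi$. They generate all tame changes, because in characteristic $0$ the powers of linear forms span the polynomial ring. So tamely equivalent frames give the same map.

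Now let $g$ be as in Theorem~\ref{thm:tame}. The isomorphism $\varphi(g)\psi g^{-1}$ induces $\varphi$ along each $g(L_i)$. It is the map attached to the frame $(g(x_1),\dots,g(x_r))$, so it is equal to $\psi$. This proves Theorem~\ref{thm:tame} and Theorem~B.

\section{Proof of Theorem~C, and examples}

\subsection{Products with a plane}
Let $A=R[x,y]$, with $R=\sO(B)$ normal, and let $W$ and $W'$ be empty. We apply Section~\ref{sec:A} to $K=\Frac(R)$; the case $p>0$, $K=\bfk$ was settled in \S~\ref{par:linear}. Here $N=Z=R$ and $U=R[x]$. By Proposition~\ref{pro:sigma}, $\sigma(R)=R'$. By~\eqref{eq:sigma} and~\eqref{eq:bilinear}, after multiplying $x'$ and $y'$ by elements of $K'$, we may assume that $\alpha$ and $\beta$ coincide with $\sigma$ on $R$. We no longer know that $x'$ and $y'$ are in $A'$.

Let $e\in\bfk^*$ have infinite order, and let $\delta$ be the automorphism $(ex,y)$. It centralizes $Z$ and is not in $T$. By Lemma~\ref{lem:T}, after a translation of $x'$, the automorphism $\varphi(\delta)$ acts on $U'$ by $Q\mapsto Q(e'x')$ for some $e'\in K'$. Since $(\delta-1)U=xR[x]$, we get $\beta(xR[x])\subset x'K'[x']$. Hence $(\beta P)(0)=\sigma(P(0))$ for all $P\in U$. Applying this to $P(x+a)$, we obtain
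\[
(\beta P)(\sigma(a))=\sigma(P(a))\qquad(\forall a\in R).
\]
In particular, $\beta(x^m)=x'^m$. Choose $s\in R'\setminus\{0\}$ with $sy'\in A'$. The translation of $y'$ by $x'^m$ preserves $A'$, so $sx'^m\in A'$ for all $m$. By normality, $x'\in A'$.

Exchanging $x$ and $y$, we obtain an element $y''\in A'\cap L_2'$ and an isomorphism $\sigma_2\colon R\to R'$ such that, for $c\in R$, the image of $(x,y+c)$ by $\varphi$ translates $y''$ by $\sigma_2(c)$. This image is $(x',y'+\sigma(c))$, and $y''\in K'[x',y']$. Therefore $y''=Q(y')+P(x')$, where $P$ and $Q$ have coefficients in $K'$, $Q$ is additive, and $Q(R')=R'$. By Lemma~\ref{lem:additive}, $\deg(Q)=1$. So
\[
R'[x',y'']\subset A'\subset K'[x',y''].
\]
The images by $\varphi$ of the translations of $\bbA^2$ act as the translations of $(x',y'')$ by $\bfk'^2$. As $\bfk'$ is infinite, $A'$ is stable under the divided partial derivatives $\partial^{[i,j]}$. For $f\in A'$, Taylor's formula gives
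\[
f(0,0)=\sum_{i,j}(-x')^i(-y'')^j\,\partial^{[i,j]}f\;\in A'\cap K'=R'.
\]
Applied to the divided derivatives of $f$, this shows that all coefficients of $f$ are in $R'$. Thus $A'=R'[x',y'']$, and the first assertion of Theorem~C is proved.

\subsection{Closed subsets of the affine space}
Let $p=0$, $X=\bbA^n_\bfk$, and $d=\dim(W)\leq n-4$. For $v\in\bfk^n\setminus\{0\}$, let $\partial_v$ be the derivative in the direction $v$, let $L_v\subset\bfk(X)$ be its kernel, and set $I_v=I\cap L_v$. The zero set of $I_v$ in $\bbA^n$ has dimension $\leq d+1$. The field $L_v$ is a ruling, and $U_v:=U_{L_v}$ contains $\exp(f\partial_v)$ for all $f\in I_v$.

Let $E$ be a space of linear forms of dimension $d+1$. Some non-zero element of $\bfk[E]$ vanishes on $W$, so $\bfk(E)$ is a cylinder, of rank $n-d-1\geq3$. Apply Theorem~\ref{thm:tame} to a frame made of linear forms. We obtain a twisted birational map $\psi_E$ such that $\varphi$ is the conjugation by $\psi_E$ on $U_v$, for every $v\in E^\perp\setminus\{0\}$.

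If $\dim(E_1+E_2)=d+2$, then $E_1^\perp\cap E_2^\perp$ contains two independent vectors, and $\psi_{E_1}=\psi_{E_2}$ by Lemma~\ref{lem:unique}. Any two spaces are joined by a chain of such steps, so $\psi_E$ does not depend on $E$. We use it to identify $\bfk'(X')$ with $\bfk(X)$. Then $\varphi$ is the identity on each $U_v$, and $U_v$ is also the group of translations of $G'$ along $L_v$.

The irreducible polynomials $\pi$ along which some element of $A'$ has a pole are finite in number, up to scalars. For $f\in I_v$, they are permuted by the divisible group $\{\exp(tf\partial_v);\,t\in\bfk\}$. So each of them is preserved, and $\pi$ divides $f\partial_v\pi$. We may choose $f$ prime to $\pi$, and then $\partial_v\pi=0$. Since this holds for all $v$, there is no such $\pi$. Thus $A'\subset A$.

Let $l$ be a linear form. Choose $v\neq0$ with $l(v)=0$, a non-zero $f\in I_v$, and $a\in A'$ with $\partial_va\neq0$. The derivations $l^mf\partial_v$ preserve $A'$, so $l^mf\partial_va\in A'$ for all $m$. By normality, $l\in A'$. Hence $A'=A$.

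Suppose that $z$ is a geometric point of $W'\setminus W$. The cone with vertex $z$ over the projective closure of $W$ meets the hyperplane at infinity in dimension $\leq d$. If the direction $v$ is not on this cone, some $f\in I_v$ does not vanish at $z$. Then $W'$, being $U_v$-invariant, contains the line through $z$ with direction $v$. These lines are dense in $\bbA^n$, which is absurd. So $W'\subset W$. The same argument, with $G$ and $G'$ exchanged, gives $W\subset W'$. Theorem~C is proved.

\subsection{Two examples}
We work over $\C$. Let $C_1,C_2,\dots$ be obtained by removing one point from pairwise non-isomorphic smooth projective curves of genus $3$ with trivial automorphism group. The units on $C_i$ are constant. So are the morphisms $\bbA^1\to C_i$, and the morphisms $C_j\to C_i$ for $j\neq i$.

\begin{eg}\label{eg:one}
Set $B_m=C_1\times\dots\times C_m$. Every automorphism of $B_m\times\bbA^1$ induces an automorphism of $B_m$, which is the identity. So $\Aut(B_m\times\bbA^1)=\sO(B_m)\rtimes\C^*$, where $\C^*$ acts by homotheties on a vector space of countably infinite dimension. As an abstract group, this does not depend on $m\geq1$.
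\end{eg}

\begin{eg}\label{eg:two}
Let $t\in\sO(C_1)$ be a non-constant function with simple zeros. Let $f\in\C[x,y]$ be a reduced equation of a smooth irreducible curve $\Sigma$ of positive genus with trivial automorphism group. The identity is the only automorphism of $\bbA^2$ that preserves $\Sigma$ (see~\cite{BS}). Consider the smooth threefold
\[
X_f=\{tz=f(x,y)\}\subset C_1\times\bbA^3.
\]
Over $\{t\neq0\}$ it is a product with $\bbA^2$, and its other fibers over $C_1$ are copies of $\Sigma\times\bbA^1$. Isomorphisms between such threefolds commute with the projections to $C_1$, so $X_f$ determines $\Sigma$.

Let $g\in\Aut(X_f)$. Then $g(x)$ is a coordinate of $\C(C_1)[x,y]$, so its Jacobian derivation is locally nilpotent. Suppose that its coefficients have a pole, of maximal order $m>0$, at a zero of $t$. At this point, $t^mg(x)$ specializes to a non-zero polynomial $P$ that vanishes on $\Sigma$, and whose Jacobian derivation is locally nilpotent. By Rentschler's theorem~\cite{Ren}, $P$ is a polynomial in one coordinate of $\C[x,y]$. This is impossible, since $\Sigma$ is not rational.

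The same holds for $g(y)$ and for $g^{-1}$, so $g$ preserves $\sO(C_1)[x,y]$. At each zero of $t$, it induces an automorphism of $\bbA^2$ that preserves $\Sigma$; hence $g\equiv\id$ modulo $t$. Conversely, such an automorphism adds a polynomial to $z=f/t$, so it lifts to $X_f$. Thus $\Aut(X_f)$ is the group of $\sO(C_1)$-automorphisms of $\sO(C_1)[x,y]$ that are congruent to the identity modulo $t$. It does not depend on $f$.
\end{eg}

\section{Appendix: growth of degrees in a group}

We prove the two auxiliary statements used in Section~\ref{sec:images}. We claim no priority for them; what matters here is that the exponent $\kappa$ depends only on the dimension. The use of Siu's inequality to compare degrees follows~\cite{Dang}. Lemma~\ref{lem:auerbach} imitates the construction of an Auerbach basis, and Proposition~\ref{pro:growth} is in the spirit of Bochi's inequality for sets of matrices~\cite{Bochi}.

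\subsection{Degrees}
Let $Y\subset\bbA^s$ be an affine variety of dimension $n\geq1$ over a field of characteristic $0$, which we may assume to be algebraically closed. Let $\overline Y$ be the normalization of its projective closure, and let $H$ be the pull-back of the hyperplane at infinity. In this appendix, automorphisms are composed as maps of $Y$. We set
\[
\deg(g)=(g^*H\cdot H^{n-1})\geq1,
\]
the intersection being computed on a projective model that resolves $g$. If $g$ is given by polynomials of degree $\leq d$, then $\deg(g)\leq d\,(H^n)$. In a finitely generated group, the degree is therefore at most exponential in the word length.

The argument for the next lemma is due to Urech~\cite{Urech}.

\begin{lem}\label{lem:finite}
If $\deg(g^q)=o(q^{1/n})$ as $q\to+\infty$, then $g$ acts locally finitely on $\sO(Y)$.
\end{lem}

\begin{proof}
Let $f$ be a coordinate function. The polar divisor of $f\circ g^i$ on $\overline Y$ is supported on $H$ and has degree $\leq\deg(g^i)$ with respect to $H$. So $f\circ g^i\in H^0(\overline Y,\deg(g^i)H)$. The functions $f\circ g^i$, for $0\leq i\leq q$, lie in a space of dimension $o(q)$, and they are linearly dependent for large $q$. Hence the orbit of $f$ spans a finite dimensional space. The coordinate functions generate $\sO(Y)$, and the lemma follows.
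\end{proof}

\subsection{Nef classes}
Siu's inequality says that if $L$ and $M$ are nef real divisor classes on a projective variety of dimension $n$, and $M$ is big, then $cM-L$ is pseudo-effective for every $c\geq n(L\cdot M^{n-1})/(M^n)$ (see~\cite[Theorem 2.2.15]{Laz}).

\begin{lem}\label{lem:auerbach}
Let $L_0,\dots,L_n$ be big and nef real classes on a projective variety of dimension $n$. There is an index $a$ such that $n^{n+1}\sum_{b\neq a}L_b-L_a$ is pseudo-effective.
\end{lem}

\begin{proof}
Choose indices $b_1,\dots,b_n$, possibly repeated, that maximize $\mu=(L_{b_1}\cdots L_{b_n})$. Let $a$ be an index that is not among them, and set $M=\sum_iL_{b_i}$. Then $(M^n)\geq\mu$ and $(L_a\cdot M^{n-1})\leq n^{n-1}\mu$. So $n^nM-L_a$ is pseudo-effective. Finally, $n\sum_{b\neq a}L_b-M$ is nef.
\end{proof}

\subsection{Polynomial growth}

\begin{pro}\label{pro:growth}
There is a constant $\kappa=\kappa(n)$ with the following property. Let $S$ be a finite subset of $\Aut(Y)$ containing the identity, and set
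\[
\ell(t)=\max\{\log\deg(g)\;;\;g\in S^t\}.
\]
If $\ell(t)=o(t)$, then $\ell(t)\leq\ell(2n)+\kappa\log t$ for all $t\geq1$.
\end{pro}

\begin{proof}
Fix $\kappa>64n^2(n+2)\log n$. For $\varepsilon>0$, set $\Phi(t)=\kappa\log t+\varepsilon t$. Since $\ell(t)=o(t)$, the function $\ell-\Phi$ attains its maximum on the positive integers at some $t$. We are going to show that $t<2n$. As $\ell$ is non-decreasing, this gives $\ell\leq\ell(2n)+\Phi$, and it remains to let $\varepsilon$ go to $0$.

Suppose that $t\geq2n$, and set $\rho=\lfloor t/(2n)\rfloor\geq t/(4n)$. Choose $g=s_1\cdots s_t$, with $s_i\in S$, such that $\log\deg(g)=\ell(t)$. For $0\leq a\leq n$, cut this word in two:
\[
f_a=s_1\cdots s_{a\rho},\qquad g_a=s_{a\rho+1}\cdots s_t.
\]
Let $b\neq a$, and set $u=(b-a)\rho/t$, so that $1/(4n)\leq|u|\leq1/2$. The product $f_bg_a$ lies in $S^{t(1+u)}$. By the choice of $t$ and the inequality $\log(1+u)\leq u-u^2/4$, we get
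\[
\log\deg(f_bg_a)-\ell(t)\leq\Phi(t(1+u))-\Phi(t)\leq(\kappa+\varepsilon t)u-\frac{\kappa}{64n^2}.
\]
With $w=\exp(-(\kappa+\varepsilon t)\rho/t)$, this reads
\begin{equation}\label{eq:offdiag}
w^b\deg(f_bg_a)\leq e^{-\kappa/(64n^2)}\,w^a\deg(g)\qquad(\forall b\neq a).
\end{equation}

Take a projective model of $\overline Y$ that resolves all the $f_b$ and all the $g_a^{-1}$. On this model, the classes $L_b=w^bf_b^*H$ and $H_a=(g_a^{-1})^*H$ are big and nef, and
\[
(L_b\cdot H_a^{n-1})=w^b\deg(f_bg_a).
\]
Let $a$ be given by Lemma~\ref{lem:auerbach}. Intersecting with $H_a^{n-1}$, and using $f_ag_a=g$ and~\eqref{eq:offdiag}, we obtain
\[
w^a\deg(g)\leq n^{n+2}\,e^{-\kappa/(64n^2)}\,w^a\deg(g).
\]
This contradicts the choice of $\kappa$.
\end{proof}

\end{document}
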